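\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\hH}{\widehat H}
\newcommand{\gren}{g_{\rm ren}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\textsc{An Interacting Ultraviolet Limit of the Charged,\\ One-Particle Yukawa Model at Infinite Bare Coupling}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a fixed nucleon with two charge states, coupled to a charged scalar meson field in three space dimensions. Perturbation theory has a Landau pole and predicts that the interaction disappears with the ultraviolet cut-off $\Lambda$. We prove that the model nevertheless has interacting ultraviolet limits. They are reached along subsequences, with a bare coupling that diverges as $g^2\sim4\log\Lambda$. Each limit has a non-negative Hamiltonian, carries a non-Fock representation of the canonical commutation relations, and interacts only at the position of the nucleon. At high energy its total meson--nucleon cross section is, on logarithmic average, one half of the unitarity bound. Wilson found this mechanism in 1970 in a drastically truncated version of the model. We treat the untruncated Hamiltonian, using a Lee--Yang theorem to close the flow equation in the infrared cut-off.
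\end{abstract}

\tableofcontents

\section{Introduction and Definition of the Model}

In $3+1$ dimensions the Yukawa interaction of nucleons and mesons is renormalizable order by order. Summation of the leading logarithms suggests, however, that the renormalized coupling vanishes when the cut-off is removed \cite{PST}. Whether some choice of the bare parameters leaves an interacting theory is a basic question, and it already arises for one nucleon without pair creation.

Deckert and Pizzo \cite{DP} studied this sector for neutral mesons and small coupling $g$. They proved that the mass shell becomes flat as $\Lambda\to\infty$, up to an error $O(|g|^{1/2})$, however the bare mass is chosen. A nucleon that cannot move and has no internal degree of freedom does not scatter mesons, so they call the limit essentially trivial.

In this paper we keep the nucleon at rest and let it exchange charge with the mesons, as in Yukawa's original theory. The coupling constant then needs renormalization. The lowest correction, and the sum of the leading logarithms that it generates, are
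\[
\gren^2=g^2-\pi^{-2}g^4\log\Lambda+\dots,\qquad \gren^{-2}\approx g^{-2}+\pi^{-2}\log\Lambda .
\]
The second formula forces $\gren\to0$ for every real choice of $g(\Lambda)$. We show that this conclusion is false:
\begin{enumerate}
\item A renormalization condition at a fixed scale can be met for all $\Lambda$. The bare coupling then satisfies $g(\Lambda)^2\sim4\log\Lambda$, and $\gren$ stays away from $0$ and $\infty$.
\item With this coupling the dynamics converges, along subsequences, to a theory with a point interaction, a non-Gaussian ground state and non-trivial scattering.
\end{enumerate}

As in the multi-scale method of \cite{Pi,DP}, we switch on the interaction from high to low momenta and carry a spectral gap along. Since $g\to\infty$, we cannot expand in $g$. A Lee--Yang theorem takes the place of the expansion, and the small parameter is the inverse of the running coupling.

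\paragraph{Definition of the Model.}
We set $\hbar$, $c$ and the meson mass equal to one. The state space is
\[
\cH:=\C^2\otimes\mathcal F(\mathfrak h),\qquad \mathfrak h:=L^2(\R^3;\C^2),
\]
where $\mathcal F$ is the bosonic Fock space, with vacuum $\Omega$ and annihilation operators $a_\alpha(k)$, $\alpha=1,2$. Charged mesons correspond to $(a_1\pm ia_2)/\sqrt2$. The Pauli matrices $\tau_1,\tau_2,\tau_3$ act on $\C^2$, and the eigenvectors of $\tau_3$ are the bare proton and neutron. The Hamiltonian is
\begin{equation}\label{H}
H_\Lambda:=H^f-j\cdot\Phi|_0^\Lambda,
\end{equation}
where:
\begin{itemize}
\item $H^f:=\sum_\alpha\int dk\,\omega(k)a_\alpha^*(k)a_\alpha(k)$ with $\omega(k):=\sqrt{k^2+1}$;
\item $j:=g(\tau_1,\tau_2)$, and $g>0$ is the bare coupling;
\item $\Phi_\alpha|_\kappa^\Lambda:=\int_{\kappa\le|k|<\Lambda}dk\,\rho(k)\,(a_\alpha(k)+a_\alpha^*(k))$ with $\rho:=(2\pi)^{-3/2}(2\omega)^{-1/2}$.
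\end{itemize}
We put $E_\Lambda:=\inf\operatorname{spec}H_\Lambda$ and $\hH_\Lambda:=H_\Lambda-E_\Lambda$. Apart from this energy shift, only $g$ will be adjusted. The ground states form a doublet, the physical proton and neutron. The \emph{on-shell coupling} $\gren$ is the norm of $j_1$ compressed to this doublet.

The operator \eqref{H} is the static limit of
\begin{equation}\label{HP}
H_{P,\Lambda}:=\sqrt{(P-P^f)^2+m^2}-m+H_\Lambda ,
\end{equation}
where $P^f$ is the field momentum. This is the fiber Hamiltonian of \cite{DP} with charge included.

The limit will be described through the field operators. Let $\mathfrak t:=\{u\in\mathfrak h:\omega^3u\in\mathfrak h\}$, with norm $\|\omega^3u\|$. For $u\in\mathfrak t$ let
\[
B(u):=a^*(u)+a(u),\qquad W(u):=e^{iB(u)} .
\]
If $u=(2\omega)^{-1/2}\hat f+i(\omega/2)^{1/2}\hat f_*$ with real $f,f_*$, then $B(u)=\phi(f)+\pi(f_*)$ is the sum of the smeared field and its conjugate momentum.

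\medskip
The closest earlier work is Wilson's \cite{W1,W2}. In \cite{W2} he keeps one meson mode per momentum scale, separates the scales by a factor above $4\cdot10^6$, and forbids double occupation of a mode. For this truncation of \eqref{H} he proves that a renormalized theory without ghosts exists, for every value of the renormalized coupling, if the bare coupling tends to infinity. To our knowledge no such limit has been constructed for \eqref{H} itself. The solvable Lee model \cite{Lee}, which keeps half of the interaction in \eqref{H}, does exhibit Landau's difficulty.

The logarithmic growth of $g^2$ agrees with perturbative calculations for the inverse-square rotator chain \cite{Ko} and the circular brane \cite{LZ}, which formally describe \eqref{H} at large $g$. See \cite{CKMR} for related results on spin impurities.

On the rigorous side, one-nucleon Yukawa models with softer interactions were renormalized in \cite{Ec,Fr}, and the model in two space dimensions in \cite{Gr}. Energy renormalization of spin-boson models with softer form factors is treated in \cite{HLV}. For form factors as singular as $\rho$, energy renormalization alone makes the standard spin-boson model trivial \cite{DM}, and \cite{FHV} constructs limits by a wave function renormalization. These two works use a dressing built from a single coupling matrix, whereas \eqref{H} has two that do not commute. For the Pauli--Fierz model, which motivated \cite{DP}, the breakdown of mass renormalization is the subject of \cite{Fu}.

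\paragraph{Notation.}
\begin{enumerate}
\item $C$ and $c$ are positive constants that may change from line to line. They, and the constants in $O(\cdot)$, are universal until stated otherwise in Section \ref{sec:limit}.
\item $H^f|_0^\kappa$ is the energy of the mesons with $|k|<\kappa$. When a scale $\kappa$ is fixed, $\omega$ means $\omega(\kappa)$.
\item $\Omega_\pm:=2^{-1/2}(1,\pm1)\otimes\Omega$ and $\tau^\pm:=(\tau_1\pm i\tau_2)/2$.
\item We write
\[
D(\kappa):=2\int_{|k|<\kappa}dk\,\frac{\rho^2}{\omega}=\frac{\kappa-\arctan\kappa}{2\pi^2},\qquad D'(\kappa)=\frac{\kappa^2}{2\pi^2\omega^2}.
\]
\end{enumerate}

\section{Strategy and Main Results}

We give the interaction an infrared cut-off $\kappa$ and place the nucleon in a static background meson field, whose value at the origin is $(h,0)$.

\begin{defn}
For $0\le\kappa\le\Lambda$ let $\cH_\kappa\subset\cH$ be the subspace without mesons of momentum $|k|<\kappa$. On it we define
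\[
H(\kappa,h):=H^f-j\cdot\Phi|_\kappa^\Lambda-hj_1,\qquad E(\kappa,h):=\inf\operatorname{spec}H(\kappa,h).
\]
For $h>0$ we denote by $\Delta(\kappa,h)$ the gap above $E(\kappa,h)$, and we set
\[
M:=-\partial_hE,\qquad\chi:=\partial_hM,\qquad\lambda:=h/M .
\]
\end{defn}

The quantity $M$ is the ground state expectation of $j_1$. It equals $g$ at $\kappa=\Lambda$. At $\kappa=0$ the nucleon produces the mean field $Me^{-|x|}/4\pi|x|$. Thus $M$ serves as a running coupling, and $\lambda$ is an energy scale. We use the following standard facts.

\begin{prop}\label{basic}
Let $0\le\kappa\le\Lambda$ and $h\ge0$.
\begin{enumerate}[label=(\roman*)]
\item $H(\kappa,h)$ is self-adjoint on the domain of $H^f$. Its spectrum below $E+\omega(\kappa)$ is discrete and depends continuously on $(\kappa,h,g)$.
\item The charge $L:=\frac12\tau_3+i\int dk\,(a_2^*a_1-a_1^*a_2)$ commutes with $H(\kappa,0)$, and $[L,j_1]=ij_2$, $[L,j_2]=-ij_1$. Let $N_\alpha$ count the mesons of type $\alpha$. Then $\mathcal C:=\tau_1(-1)^{N_2}$ commutes with $H(\kappa,h)$ and anticommutes with $j_2$.
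\item For $h>0$ the ground state $\Psi$ is unique, $\langle\Omega_+,\Psi\rangle\ne0$, $\mathcal C\Psi=\Psi$, and $0<M\le g$. For $h=0$ the ground states are spanned by two unit vectors $\Psi_\pm$ with $\mathcal C\Psi_\pm=\pm\Psi_\pm$ and $\langle\Omega_\pm,\Psi_\pm\rangle\neq0$, and $j_1$ has opposite expectations in them.
\end{enumerate}
\end{prop}

\begin{proof}
For (i) see \cite{AH,DG}. Claim (ii) is a computation. In (iii) we may discard the uncoupled modes $|k|\ge\Lambda$ and apply the Perron--Frobenius theorem. For $h>0$ the semigroup improves positivity in the particle representation of the charged mesons, with $\tau_3$ diagonal. For $h=0$ the restriction to $\mathcal C=\pm1$ is $H^f\mp g\Phi_1(-1)^{N_2}-g\Phi_2$. Its semigroup improves positivity if type 1 is taken in the Schr\"odinger representation and type 2 in the particle representation. The symmetry $\tau_2(-1)^{N_1}$ exchanges the two sectors and reverses $j_1$.
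\end{proof}

The argument has five steps.
\begin{enumerate}
\item A Lee--Yang theorem bounds the truncated $(n+1)$-point functions of $j$ by $CM/h^n$, for all $g$, $\kappa$ and $\Lambda$ (Lemmas \ref{LY} and \ref{cum}).
\item The dependence on $\kappa$ obeys an exact hierarchy of equations (Lemma \ref{flow}). If $\lambda\gtrsim\omega$, step 1 closes the equations for the two-point functions up to relative errors $O(M^{-2})$.
\item For the two-point function of $j_2$, the flow amplifies these errors. A spectral gap at higher scales prevents this (Lemma \ref{transv}). In turn, control of that function propagates the gap to lower scales (Theorem \ref{gap}).
\item This yields $dM^2/d\log\kappa\approx4$ (Lemma \ref{run}).
\item The information on $E(\kappa,h)$ gives operator inequalities for $\hH_\Lambda$ that are uniform in $\Lambda$ (Lemma \ref{hat}). They imply both compactness and non-triviality.
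\end{enumerate}
The flow equation is Polchinski's \cite{Po}, in the Hamilton--Jacobi form of \cite{BK}. Lee--Yang bounds were used to control a hierarchical renormalization group in \cite{HHW}. The passage from field bounds to a limit follows the pattern of \cite{GJ,Gr}.

\medskip\noindent\textbf{Main Results.}
We prescribe the value $R$ of the running coupling at a scale $\lambda_0$:
\begin{equation}\label{RC}
M(0,\lambda_0R)=R .
\end{equation}

\begin{thm}\label{main1}
There are universal constants $R_*,c>0$ with the following property. Let $R\ge R_*$ and $\lambda_0\ge1$. For every $\Lambda>1$, equation \eqref{RC} has a largest solution $g=g(\Lambda)$. For this bare coupling,
\[
\lim_{\Lambda\to\infty}\frac{g(\Lambda)^2}{\log\Lambda}=4,
\qquad\text{and}\qquad
\frac{c}{\lambda_0R}\le\gren\le R\quad\text{for all }\Lambda>1 .
\]
\end{thm}

The proof is at the end of Section \ref{sec:run}. The second result constructs the limit. To describe the field near the nucleon we use
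\[
Q_\kappa:=\Phi|_0^\kappa/D(\kappa).
\]
On a classical field $q\,e^{-|x|}/4\pi|x|$ with $q\in\R^2$ this observable takes the value $q$. It therefore measures the source strength seen at distance $1/\kappa$.

\begin{thm}\label{main2}
Fix $R\ge R_*$ and $\lambda_0\ge1$, let $g=g(\Lambda)$, and let $\Psi_\Lambda$ be normalized ground states of $H_\Lambda$. Every sequence $\Lambda\to\infty$ has a subsequence along which all the functions
\begin{equation}\label{corr}
\big\langle\Psi_\Lambda,\,W(u_0)e^{-it_1\hH_\Lambda}W(u_1)\cdots e^{-it_n\hH_\Lambda}W(u_n)\Psi_\Lambda\big\rangle,\qquad t_i\in\R,\ u_i\in\mathfrak t,
\end{equation}
converge, and the following holds.
\begin{enumerate}[label=(\roman*)]
\item The limits are the corresponding functions of a strongly continuous Weyl system $W$ on a Hilbert space $\cH_\infty$, a self-adjoint operator $H_\infty\ge0$, and a unit vector $\Psi_\infty$ with $H_\infty\Psi_\infty=0$.
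\item The interaction is located at the origin. If $B(u)=\phi(f)+\pi(f_*)$ with $f,f_*\in C_c^\infty(\{|x|>|t|\})$, then $e^{itH_\infty}W(u)e^{-itH_\infty}=W(e^{it\omega}u)$.
\item There are numbers $r_\kappa>0$ with $r_\kappa^2/\log\kappa\to4$ such that, for all large $\kappa$,
\begin{equation}\label{sing}
(|Q_\kappa|-r_\kappa)^2\le C\,(1+H_\infty/\kappa).
\end{equation}
The representation $W$ is disjoint from the Fock representation, and the state $\Psi_\infty$ is not quasi-free.
\item For radial $u\in C_c^\infty(\R^3\setminus\{0\})$ and $\alpha=1,2$, the scattering states
\[
\Psi_\alpha^\pm(u):=\lim_{t\to\pm\infty}e^{itH_\infty}a_\alpha^*(e^{-it\omega}u)\Psi_\infty
\]
exist and have norm $\|u\|$. The total cross sections $\sigma_\alpha$, defined by
\[
\|\Psi^+_\alpha(u)-\Psi^-_\alpha(u)\|^2=\frac1\pi\int dk\,k^2\sigma_\alpha(|k|)\,|u(k)|^2,
\]
satisfy $0\le k^2\sigma_\alpha\le4\pi$ and
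\begin{equation}\label{cross}
\lim_{p\to\infty}\frac1{\log p}\int_1^p\frac{dk}{k}\;k^2\,\frac{\sigma_1(k)+\sigma_2(k)}2=2\pi .
\end{equation}
\end{enumerate}
\end{thm}

By \eqref{sing}, the modulus of the field near the nucleon behaves like $\sqrt{4\log(1/|x|)}\,/\,4\pi|x|$ in every state of finite energy. The factor one half between \eqref{cross} and the unitarity bound has a simple interpretation. Mesons that would change this modulus are not scattered at high energy, while those that turn the direction of the field are scattered maximally.

\begin{cor}\label{recoil}
The limits of \eqref{corr} do not change if $\hH_\Lambda$ is replaced by $H_{P,\Lambda}-E_\Lambda$, with $m\ge\Lambda^3$ and $|P|\le\Lambda$.
\end{cor}

So the model of \cite{DP} has an interacting limit once charge is included and the bare mass and coupling are suitably chosen. Theorem \ref{main2} and the corollary are proved in Section \ref{sec:limit}.

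\begin{rem}
We do not prove that the limit is independent of the subsequence. Nor do we prove that $\gren$ takes every positive value, as it does in Wilson's truncation. The freely prescribed quantity here is $R$.
\end{rem}

\section{Control of the Flow and the Spectral Gap}

In this section $\Lambda$ and $g$ are fixed. For bounded measurable $\xi:[-T,T]\to\C^2$ define the time-ordered expectations
\[
Z^\pm(\xi):=\Big\langle\Omega_\pm,\mathcal T\exp\Big(-\int_{-T}^Tdt\,\big(H(\kappa,0)-\xi(t)\cdot j\big)\Big)\Omega_\pm\Big\rangle,\qquad Z:=Z^+ .
\]
The Dyson expansion and Wick's theorem give
\begin{equation}\label{wick}
Z=\exp\Big(\frac12\iint dt\,ds\,\Pi_\kappa(t-s)\frac{\delta}{\delta\xi(t)}\cdot\frac{\delta}{\delta\xi(s)}\Big)Z\big|_{\kappa=\Lambda},
\end{equation}
where
\[
\Pi_\kappa(t):=\int_\kappa^\Lambda dk\,D'(k)\,\frac{\omega(k)}2e^{-\omega(k)|t|}\ \ge0 .
\]
With $z_\pm:=\xi_1\mp i\xi_2$ we have $\xi\cdot j=g(z_+\tau^++z_-\tau^-)$, and the exponent in \eqref{wick} equals $2\iint\Pi_\kappa(t-s)\,\delta^2/\delta z_+(t)\delta z_-(s)$.

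The first lemma adapts known Lee--Yang theorems for quantum spins and rotators \cite{SF,Du}. Its proof uses the method of \cite{HL,LS}.

\begin{lem}\label{LY}
If $\inf_t\Re z_\pm(t)>0$, then $Z(\xi)\ne0$ and $\Re\,\delta\log Z/\delta z_\pm(t)\ge0$. If $\xi=(h,0)$ is constant and $\Re h>0$, then $|Z^-|\le|Z^+|$.
\end{lem}

\begin{proof}
Call a polynomial \emph{stable} if it has degree at most one in each variable and does not vanish when all variables have positive real part. For stable $F$, at such points, either $\partial_xF=0$ or $\Re(F/\partial_xF)>0$. Indeed, the zero of $F$ in the variable $x$ lies in the closed left half-plane.

For $b\ge0$ the operator $1+b\,\partial_x\partial_y$ preserves stability. This is clear if $\partial_yF\equiv0$. Otherwise $F_1:=\partial_yF=\lim_{y\to+\infty}F/y$ is stable by Hurwitz's theorem, and
\[
\Re\frac{F+b\,\partial_xF_1}{F_1}=\Re\frac F{F_1}+b\,\Re\frac{\partial_xF_1}{F_1}>0 .
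\]

Split $[-T,T]$ into $n$ equal intervals $I_i$. For $|\zeta|<1$ let $e:=(1+\zeta,1-\zeta)^{\sf T}$ and
\[
F_0:=e^{\sf T}\prod_{i}(1+x_i\tau^+)(1+y_i\tau^-)\,e,
\]
with later intervals to the left. The two kinds of factors act on a vector $(s_1,s_2)$ by $s_1/s_2\mapsto s_1/s_2+x_i$ and by $s_2/s_1\mapsto s_2/s_1+y_i$. They preserve the condition $\Re(s_1/s_2)>0$, which $e$ satisfies. Two vectors with this property have $s_1s_1'+s_2s_2'\neq0$. Hence $F_0$ is stable, and so is
\[
F:=\prod_{i,l}(1+b_{il}\,\partial_{x_i}\partial_{y_l})F_0,\qquad b_{il}:=2g^2\iint_{I_i\times I_l}\Pi_\kappa(t-s)\,dt\,ds .
\]

Put $x_i=g\int_{I_i}z_+$ and $y_i=g\int_{I_i}z_-$. Then $F$ is a discretization of the series \eqref{wick}, with $e$ as boundary vector. The terms with $r$ contractions and $s$ factors of $\xi$ are bounded by $A^{r+s+1}/(r!\,s!)$, with $A$ independent of $n$. So $F$ converges as $n\to\infty$, locally uniformly in $(\xi,\zeta)$. The limit is $2Z(\xi)$ if $\zeta=0$. By the symmetry $\mathcal C$, it is $2(Z^++\zeta^2Z^-)$ if $\xi=(h,0)$.

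The limit is positive at $\zeta=0$, $\xi=(1,0)$. By Hurwitz's theorem it has no zeros in the stated convex domain. This proves $Z\ne0$ and $|Z^-|\le|Z^+|$. The sign of the logarithmic derivatives is inherited from $F$.
\end{proof}

Let $h>0$. As $T\to\infty$, the functional derivatives of $\log Z$ at $\xi=(h,0)$ converge to the truncated imaginary-time correlation functions $\langle j_{\alpha_0}(t_0);\dots;j_{\alpha_n}(t_n)\rangle$ of the ground state. By Proposition \ref{basic} they decay exponentially in $\max|t_i-t_l|$, uniformly in $T$ and locally uniformly in $(\kappa,h)$. We use this qualitative decay only to exchange $T\to\infty$ with time integrals. Set
\[
G_\alpha(p):=\int dt\,e^{ipt}\langle j_\alpha(t);j_\alpha(0)\rangle .
\]

\begin{lem}\label{cum}
Let $h>0$.
\begin{enumerate}[label=(\roman*)]
\item For $1\le n\le3$ and functions with $|f_i|\le1$,
\[
\Big|\int dt_1\cdots dt_n\,\langle j_{\alpha_0}(0);j_{\alpha_1}(t_1);\dots;j_{\alpha_n}(t_n)\rangle\prod_if_i(t_i)\Big|\le\frac{CM}{h^n}.
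\]
\item $0\le G_1(p)\le\chi\le1/\lambda$, and $\lambda$ increases strictly to infinity with $h$.
\item Let $\psi$ be a normalized eigenvector of $H=H(\kappa,h)$ with eigenvalue $e$. The spectral measure $\nu_\psi$ of $H-e$ in the vector $j_2\psi$ has no atom at $0$, and
\begin{equation}\label{ward}
\int\frac{d\nu_\psi(x)}x=\frac{\langle\psi,j_1\psi\rangle}{2h}.
\end{equation}
In particular $d\varrho:=2\lambda\,d\nu_\Psi/x$ is a probability measure on $[\Delta,\infty)$, and
\begin{equation}\label{spec}
\lambda G_2(p)=\int\frac{x^2}{x^2+p^2}\,d\varrho(x).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(i) The two functions $\delta\log Z/\delta z_\pm(0)$ are holomorphic in $\xi$, with non-negative real part, on the ball of radius $h/2$ around $(h,0)$ in the supremum norm. Their values at the center are real, and their sum there tends to $M$. By the Schwarz lemma, each is bounded on the ball of radius $h/4$ by three times its central value. Now apply Cauchy's estimate and let $T\to\infty$.

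(ii) The spectral theorem gives $0\le G_1(p)\le G_1(0)=\chi$. The function $h\mapsto\delta\log Z/\delta\xi_1(0)$ maps the right half-plane into its closure, so the Schwarz--Pick lemma gives $\chi\le M/h$. Thus $\lambda$ is non-decreasing. It is real analytic, and it is unbounded because $M\le g$. So it is strictly increasing.

(iii) Proposition \ref{basic}(ii) gives $(H-e)L\psi=ihj_2\psi$. Hence there is no atom at $0$, and the left side of \eqref{ward} equals $(ih)^{-1}\langle\psi,j_2L\psi\rangle$. This number is real, so it equals $(2ih)^{-1}\langle\psi,[j_2,L]\psi\rangle$. Finally, $G_2(p)=\int2x(x^2+p^2)^{-1}d\nu_\Psi(x)$.
\end{proof}

The \emph{characteristics} are the solutions of $dh/d\kappa=D'(\kappa)M(\kappa,h)$. A dot denotes the derivative $\partial_\kappa+D'M\partial_h$ along them. Let
\[
w(p):=\frac{\omega^2}{\omega^2+p^2},\qquad J:=\int\frac{dp}{2\pi}\,w(p)\big(G_1(p)+G_2(p)\big).
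\]
Since $\int w\,dp/2\pi=\omega/2$, Lemma \ref{cum}(i) implies
\begin{equation}\label{Jb}
|\partial_h^nJ|\le C\omega/(\lambda h^n),\qquad n=0,1,2 .
\end{equation}

\begin{lem}\label{flow}
For $h>0$,
\begin{equation}\label{fl}
\dot M=-\tfrac12D'\,\partial_hJ,\qquad
\big|\dot G_\alpha(p)+D'w(p)G_\alpha(p)^2\big|\le\frac{CD'\omega}{\lambda^3M^2}.
\end{equation}
In particular $|\dot M|/M\le CD'\omega/h^2$.
\end{lem}

\begin{proof}
By \eqref{wick}, the function $F=\log Z$ satisfies
\[
-\partial_\kappa F=\frac{D'}2\sum_\beta\iint dt\,ds\,\frac\omega2e^{-\omega|t-s|}
\Big(\frac{\delta^2F}{\delta\xi_\beta(t)\delta\xi_\beta(s)}+\frac{\delta F}{\delta\xi_\beta(t)}\frac{\delta F}{\delta\xi_\beta(s)}\Big).
\]
The kernel has Fourier transform $w$. Differentiate once or twice at $\xi=(h,0)$, and let $T\to\infty$ in the equation integrated over $\kappa$. By the symmetry $\mathcal C$, the functions $\langle j_2\rangle$ and $\langle j_1;j_2\rangle$ vanish.

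One derivative gives $-\partial_\kappa M=\frac12D'\partial_hJ+D'M\chi$. Two derivatives give
\begin{multline*}
-\partial_\kappa G_\alpha(p)=D'M\partial_hG_\alpha(p)+D'w(p)G_\alpha(p)^2\\
+\frac{D'}2\sum_\beta\int\frac{dq}{2\pi}w(q)\int dr\,dt\,ds\,e^{ipr+iq(t-s)}\langle j_\alpha(0);j_\alpha(r);j_\beta(t);j_\beta(s)\rangle .
\end{multline*}
The last term is $O(D'\omega M/h^3)$ by Lemma \ref{cum}(i). The final claim follows from \eqref{Jb}.
\end{proof}

The error in \eqref{fl} is small if $M$ is large and $\lambda\gtrsim\omega$. We now single out such a region. Below, $K$ is a sufficiently large universal constant, and the constants $C$ do not depend on it.

\begin{defn}
Fix $\lambda_0\ge1$ and let $\ell(\kappa):=\lambda_0+\frac9{10}D(\kappa)$. A point $(\kappa,h)$ is \emph{admissible} if $\lambda(\kappa,h)\ge\ell(\kappa)$. The coupling $g$ is \emph{strong} if
\begin{equation}\label{strong}
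M(\kappa,K\ell(\kappa))\ge K\qquad\text{for all }\kappa\in[0,\Lambda].
\end{equation}
\end{defn}

If $g$ is strong, then $\lambda(\kappa,K\ell)\le\ell$, so admissible points have $h\ge K\ell$. Also $2\pi^2D\ge\omega-1-\pi/2$. Hence, at admissible points,
\begin{equation}\label{adm}
M\ge K,\qquad \omega\le\frac{20\pi^2}9\,\lambda .
\end{equation}

The next lemma shows that $M$ varies slowly, both along characteristics and in $h$.

\begin{lem}\label{slow}
Let $g$ be strong.
\begin{enumerate}[label=(\roman*)]
\item A characteristic that starts at an admissible point stays admissible as $\kappa$ increases. Along it, $\dot\lambda=D'\,(1+O(M^{-2}))$, and with $\lambda$ as parameter,
\begin{equation}\label{sl}
\Big|\frac{dM^2}{d\log\lambda}\Big|\le C,\qquad\Big|\frac{d\log M^2}{d\log\lambda}\Big|\le\frac12 .
\end{equation}
\item At admissible points $\chi\le C/(\lambda M^2)$. Consequently, at fixed $\kappa$,
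\begin{equation}\label{rigid}
\frac12\le1-\frac C{M^2}\le\frac{\partial\log\lambda}{\partial\log h}\le1,\qquad0\le\frac{\partial M^2}{\partial\log\lambda}\le C .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $\dot\lambda=D'-\lambda\dot M/M$. So Lemma \ref{flow} gives $|\dot\lambda-D'|\le CD'\omega/(\lambda M^2)$ everywhere. By \eqref{adm} and continuity, $\dot\lambda\ge\frac9{10}D'=\ell'$ in a neighborhood of the admissible set. Hence this set is not left. The bounds \eqref{sl} follow from $|M\dot M|\le CD'\omega/\lambda^2$ and \eqref{adm}.

(ii) Equation \eqref{fl} for $\chi=G_1(0)$ gives $-d\chi/d\lambda\le2\chi^2+C_0(\lambda M)^{-2}$ with a universal $C_0$. So $y:=\lambda M^2\chi$ obeys
\[
-\lambda\frac{dy}{d\lambda}\le-\frac y2+\frac{2y^2}{K^2}+C_0 .
\]
At $\kappa=\Lambda$ we have $M=g$ for all $h>0$, so $y=0$. For large $K$ the right side is negative at $y=4C_0$. Therefore $y\le4C_0$ as $\kappa$ decreases. The bounds \eqref{rigid} follow from $\partial\log\lambda/\partial\log h=1-\lambda\chi$.
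\end{proof}

We compare $G_2$ with the solution of the flow equation without its error term:
\[
G^0(p):=\frac1{\lambda+S(p)},\qquad S(p):=\int_\kappa^\Lambda dk\,D'(k)\frac{p^2}{\omega(k)^2+p^2}.
\]
Since $D'(k)\le k/(2\pi^2\omega(k))$,
\begin{equation}\label{Sb}
0\le S(p)\le\frac{p^2}{2\pi^2\omega}.
\end{equation}

\begin{lem}\label{transv}
Let $g$ be strong and $(\kappa,h)$ admissible. Assume that $\Delta\ge\omega/2$ on the part of the characteristic through $(\kappa,h)$ that lies above $[\kappa,\Lambda]$. Then, at $(\kappa,h)$,
\begin{equation}\label{tr}
\lambda\,|G_2(p)-G^0(p)|\le CM^{-1/2}\,(1+p^2/\lambda^2).
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{slow}(i), $\dot\lambda+\dot S=D'w+O(D'M^{-2})$. So $G^0$ also satisfies the second relation in \eqref{fl}, with error $O(D'(\lambda M)^{-2})$. Both $G_2$ and $G^0$ lie in $[0,1/\lambda]$. For large $K$, their difference $\delta$ therefore obeys
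\[
\Big|\frac{d\delta}{d\lambda}\Big|\le\frac9{4\lambda}|\delta|+\frac C{\lambda^2M^2}.
\]
Follow the characteristic to a later point, marked by the subscript $1$, where $\lambda_1=N\lambda$. Gronwall's inequality and \eqref{sl} give
\begin{equation}\label{gron}
\lambda|\delta|\le N^{5/4}\,\lambda_1|\delta_1|+CN^{7/4}M^{-2}.
\end{equation}

Choose $N=M^{4/5}\ge2$, if this value is reached. Then $\lambda_1\le2(\lambda_1-\lambda)\le4D(\kappa_1)\le\omega_1$. By \eqref{spec}, \eqref{Sb} and the assumption on the gap,
\[
\lambda_1|\delta_1|\le\max\{p^2/\Delta_1^2,\ S_1/\lambda_1\}\le Cp^2/\lambda_1^2 .
\]
So \eqref{gron} is at most $CN^{-3/4}p^2/\lambda^2+CN^{7/4}M^{-2}=CM^{-3/5}(1+p^2/\lambda^2)$.

Otherwise stop at $\kappa_1=\Lambda$, where $N\le M^{4/5}$. There $S_1=0$, and $\varrho$ is concentrated at $2gh_1=2g^2\lambda_1$. Hence $\lambda_1|\delta_1|\le p^2/(4g^4\lambda_1^2)$. Since $g\ge M$, the claim again follows from \eqref{gron}.
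\end{proof}

We can now remove the assumption on the gap.

\begin{thm}\label{gap}
If $g$ is strong, then $\Delta\ge\omega/2$ at all admissible points. In particular \eqref{tr} holds at all of them.
\end{thm}

\begin{proof}
Consider the characteristic that starts at a given admissible point. At its end $\kappa=\Lambda$ we have $\Delta=\min\{2g^2\lambda,\omega\}=\omega$. Let $[\kappa,\Lambda]$ be the largest interval on which $\Delta\ge\omega/2$, and suppose that $\kappa$ is not the starting value. Then $\kappa>0$, $\Delta=\omega/2$ at $\kappa$, and \eqref{tr} holds there. We show that $\Delta>\omega/2$ slightly below $\kappa$, which is a contradiction.

\emph{Step 1: adding a slice.} Write $H=H(\kappa,h)$ and $\tilde j:=(j_1-M,j_2)$. The Hamiltonian at the point $\kappa-\epsilon$ of the characteristic is the sum of $H$, the free energy of the slice $\kappa-\epsilon\le|k|<\kappa$, and the perturbation
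\[
-j\cdot\Phi|_{\kappa-\epsilon}^\kappa+(\epsilon D'M+o(\epsilon))\,j_1 .
\]
The perturbation has relative size $O(\epsilon^{1/2})$. The free slice does not change the spectrum below $E+\omega(\kappa-\epsilon)$. So each of the isolated eigenvalues $e\in\{E,E+\Delta\}$ is shifted, up to $o(\epsilon)$, by the eigenvalues of
\[
\epsilon D'\Big(Mj_1-\frac\omega2\sum_\alpha j_\alpha(H-e+\omega)^{-1}j_\alpha\Big)
\]
compressed to its eigenspace. On that space $\omega(H-e+\omega)^{-1}=1$. Hence the expectation of this operator in a unit eigenvector $\psi$ is $\frac12\epsilon D'(M^2-X_1-X_2)$, where
\[
X_\alpha:=\omega\,\big\langle\tilde j_\alpha\psi,(H-e+\omega)^{-1}\tilde j_\alpha\psi\big\rangle\ge0 .
\]
The gap therefore decreases by at most $\frac12\epsilon D'\max_\psi(X_1+X_2)+o(\epsilon)$, where $\psi$ ranges over the unit eigenvectors for $e=E+\Delta$. The quantity $\omega/2$ decreases by $\epsilon\kappa/2\omega+o(\epsilon)$, and $D'\le\kappa/(2\pi^2\omega)$. So it suffices to prove
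\begin{equation}\label{goal}
X_1+X_2<2\pi^2\qquad\text{for }e=E+\Delta .
\end{equation}

\emph{Step 2: the term $X_1$.} We have $H-\eta j_1\ge E(\kappa,h+\eta)$. For $|\eta|\le h/2$, Taylor's formula and Lemma \ref{cum} give
\[
\eta\,\tilde j_1\le H-E+\tfrac12\chi\eta^2+CM|\eta|^3/h^2 .
\]
Take $\eta=\pm M^{1/3}\omega$. By \eqref{adm} and Lemma \ref{slow}(ii), the last two terms are at most $C\omega$. With $A:=H-e+\omega=H-E+\omega/2$ we obtain
\[
\|A^{-1/2}\tilde j_1A^{-1/2}\|\le CM^{-1/3}/\omega .
\]
Since $A\psi=\omega\psi$, it follows that $X_1\le CM^{-2/3}$ and $|\langle\psi,\tilde j_1\psi\rangle|\le CM^{-1/3}$.

\emph{Step 3: the term $X_2$.} Let $\theta:=\varrho(\{\Delta\})$. Use \eqref{spec}, \eqref{tr}, \eqref{Sb} and \eqref{adm} at $p=\omega/10$:
\[
\frac{\theta}{26}=\frac{\theta p^2}{\Delta^2+p^2}\le1-\lambda G_2(p)\le\frac{S(p)}\lambda+CM^{-1/2}\le\frac1{90}+CM^{-1/2}.
\]
Thus $\theta\le3/10$ for large $K$.

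The measure $\nu_\psi$ is carried by $\{-\Delta\}\cup(0,\infty)$. Its atom at $-\Delta$ is
\[
\beta=|\langle\Psi,j_2\psi\rangle|^2\le\nu_\Psi(\{\Delta\})=\frac{\omega\theta}{4\lambda}.
\]
By \eqref{ward}, Step 2 and \eqref{adm},
\begin{align*}
X_2&\le2\beta+\omega\int_{x>0}\frac{d\nu_\psi}x=4\beta+\frac{\omega\langle\psi,j_1\psi\rangle}{2h}\\
&\le\frac\omega{2\lambda}\big(2\theta+1+CM^{-4/3}\big)\le\frac{16\pi^2}9+CM^{-4/3}.
\end{align*}
For large $K$ this proves \eqref{goal}.
\end{proof}

\section{The Running Coupling}\label{sec:run}

We now evaluate the right side of the equation for $M$ and then choose $g(\Lambda)$.

\begin{lem}\label{beta}
If $g$ is strong, then at admissible points
\[
2M\dot M=D'\Big(\int\frac{dp}{2\pi}\,w(p)\,G^0(p)^2+O\big(\omega\lambda^{-2}M^{-1/8}\big)\Big).
\]
\end{lem}

\begin{proof}
Let $J^0(\lambda):=\int\frac{dp}{2\pi}\,w/(\lambda+S)$, so that $|\partial_\lambda^nJ^0|\le C\omega/\lambda^{n+1}$ for $n\le2$. Use \eqref{tr} for $|p|\le M^{1/4}\omega$, and $|G_2-G^0|\le1/\lambda$ for larger $|p|$. Together with $G_1\le\chi\le C/(\lambda M^2)$ this gives
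\[
|J-J^0|\le C\omega\lambda^{-1}M^{-1/4}.
\]
Apply this at the admissible points $h$ and $(1+s)h$, with $s=M^{-1/8}$. By \eqref{rigid}, the two values of $\lambda$ differ by $s\lambda(1+O(M^{-2}))$. Taylor's formula and \eqref{Jb} yield
\[
h\,\partial_hJ=\lambda\,\partial_\lambda J^0+O\big(\omega\lambda^{-1}(s+M^{-1/4}/s)\big).
\]
Finally $2M\dot M=-D'\lambda^{-1}h\,\partial_hJ$ by \eqref{fl}.
\end{proof}

For strong $g$ there is a unique $h_0$ with $\lambda(0,h_0)=\lambda_0$. Let $R_\kappa$ be the value of $M$ on the characteristic that starts at $(0,h_0)$. Note that $R_\Lambda=g$.

\begin{lem}\label{run}
Let $g$ be strong. For every $\epsilon>0$ there is a constant $C_\epsilon$, depending only on $\epsilon$, such that for $0\le\kappa\le\Lambda$,
\begin{equation}\label{running}
\big|R_\kappa^2-R_0^2-4\log(1+\kappa/\lambda_0)\big|\le\epsilon\log(1+\kappa/\lambda_0)+C_\epsilon .
\end{equation}
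Moreover, $|M^2-R_\kappa^2|\le C$ at every point $(\kappa,h)$ with $\ell\le\lambda\le2\ell$.
\end{lem}

\begin{proof}
Integrating Lemma \ref{slow}(i), with the help of \eqref{sl}, gives
\[
\lambda=\lambda_0+D(\kappa)+O(\lambda R_\kappa^{-2})
\]
on the characteristic. In particular $\ell\le\lambda\le2\ell$ there, and the last claim follows from \eqref{rigid}. Also, by \eqref{sl},
\begin{equation}\label{crude}
|dR_\kappa^2/d\kappa|\le C/(\lambda_0+\kappa).
\end{equation}

Suppose that $R_\kappa$, $\kappa/\lambda_0$ and $\Lambda/\kappa$ all tend to infinity. Then $2\pi^2\lambda/\kappa\to1$ and $2\pi^2S(\kappa y)/\kappa\to y\arctan y$. Lemma \ref{beta} and dominated convergence give
\[
\kappa\frac{dR^2_\kappa}{d\kappa}\longrightarrow\pi\int_\R\frac{dy}{(1+y^2)(1+y\arctan y)^2}
=\pi\Big[\frac y{1+y\arctan y}\Big]_{-\infty}^{\infty}=4 .
\]
So there is $A_\epsilon$ such that $|\kappa\,dR_\kappa^2/d\kappa-4|\le\epsilon$ whenever $R_\kappa\ge A_\epsilon$ and $A_\epsilon\lambda_0\le\kappa\le\Lambda/A_\epsilon$.

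Take $K\ge A_1$. Using \eqref{crude} outside this range of $\kappa$, we get \eqref{running} for $\epsilon=1$. That case shows that $R_\kappa\ge A_\epsilon$ once $\kappa/\lambda_0$ exceeds a constant depending only on $\epsilon$. The general case follows.
\end{proof}

From now on $K$ is fixed.

\begin{proof}[\textbf{Proof of Theorem \ref{main1}}]
\emph{Existence of $g(\Lambda)$.} Integrate the last bound of Lemma \ref{flow} along a characteristic. For $h\ge1$ it gives $M(\kappa,h)\ge g\,e^{-C\Lambda^2}$. So at fixed $\Lambda$ all large $g$ are strong and satisfy $M(0,\lambda_0R)>R$. On the other hand, no $g<K$ is strong.

Let $g_1$ be the supremum of the couplings that are not strong. By continuity and compactness, $g_1$ is strong, and \eqref{strong} is an equality at some $\kappa_1$. At that point $M=K$ and $\lambda=\ell$. Lemma \ref{run} gives $R_{\kappa_1}^2\le K^2+C$, and then $R_0^2\le K^2+C$. Choose $R_*$ with $R_*^2$ larger than this bound.

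At $g=g_1$ we must have $M(0,\lambda_0R)<R$. Otherwise $\lambda(0,\lambda_0R)\le\lambda_0$, so $h_0\ge\lambda_0R$ and $R_0\ge R\ge R_*$. By continuity in $g$, equation \eqref{RC} has a largest solution $g(\Lambda)$, and $g(\Lambda)>g_1$. Thus $g(\Lambda)$ is strong, $h_0=\lambda_0R$, and $R_0=R$. Now \eqref{running} at $\kappa=\Lambda$ gives $g(\Lambda)^2/\log\Lambda\to4$.

\emph{The on-shell coupling.} First-order perturbation theory gives $\gren=M(0,0+)$, which is at most $M(0,h_0)=R$.

For the lower bound we use a subharmonicity argument of the kind in \cite{PL}. Take $\kappa=0$ and $\xi=(h,0)$. By Lemma \ref{LY}, the function
\[
v_T(h):=\frac1{2T}\log|Z^-/Z^+|
\]
is subharmonic and non-positive for $\Re h>0$. The points of $[h_0,2h_0]$ are admissible, and $\Omega_-\perp\Psi$ there. So Theorem \ref{gap} gives $v_T\le-1/4$ on this interval when $T$ is large.

In the right half-plane slit along $[h_0,2h_0]$, the harmonic measure of the slit, seen from a small $h>0$, is at least $ch/h_0$. This follows from Hopf's lemma and scaling. Hence $v_T(h)\le-ch/h_0$ for such $h$.

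For small $h>0$, Proposition \ref{basic}(iii) shows that $-v_T(h)$ converges, as $T\to\infty$, to the splitting of the ground state doublet. This splitting is $2\gren h+O(h^2)$. Letting $h\to0$ gives $\gren\ge c/h_0$.
\end{proof}

\section{The Ultraviolet Limit and Scattering}\label{sec:limit}

Let $g=g(\Lambda)$ and $\hH=\hH_\Lambda$. Define $\kappa_0$ by $D(\kappa_0)=20\lambda_0$, and assume $\Lambda\ge\kappa_0$. The following lemma transfers the results for $h>0$ to the Hamiltonian without background field.

\begin{lem}\label{hat}
For $\kappa_0\le\kappa\le\Lambda$ and $D=D(\kappa)$, in the sense of quadratic forms,
\begin{gather}
(|Q_\kappa|-R_\kappa)^2\le C\,(1+\hH/\kappa),\label{hat1}\\
\tfrac12D|Q_\kappa|^2-\omega\le H^f|_0^\kappa\le\hH+\tfrac12D|Q_\kappa|^2 .\label{hat2}
\end{gather}
\end{lem}

\begin{proof}
Let $A_\alpha:=\int_{|k|<\kappa}\rho\,a_\alpha$. The Schwarz inequality gives $\sum_\alpha A_\alpha^*A_\alpha\le\frac12DH^f|_0^\kappa$. Also $[A_\alpha,A_\alpha^*]\le\frac12\omega D$ and $(A_\alpha+A_\alpha^*)^2\le4A_\alpha^*A_\alpha+2[A_\alpha,A_\alpha^*]$. This proves the first inequality in \eqref{hat2}.

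The two components of $\Phi|_0^\kappa$ commute with each other and with $H(\kappa,0)$. Diagonalizing them and using rotation invariance, we get
\[
H_\Lambda\ge H^f|_0^\kappa+E(\kappa,D|Q_\kappa|)=H^f|_0^\kappa-\tfrac12D|Q_\kappa|^2+V(|Q_\kappa|),
\]
where $V(r):=\frac12Dr^2+E(\kappa,Dr)$. As a trial state, take the ground state of $H(\kappa,Dr)$ times the coherent state with $a(k)=(r\rho/\omega(k),0)$ for $|k|<\kappa$. This shows $E_\Lambda\le V(r)$ for all $r$. Therefore
\begin{equation}\label{BO}
\hH\ge H^f|_0^\kappa-\tfrac12D|Q_\kappa|^2+V(|Q_\kappa|)-\min V ,
\end{equation}
which contains the second inequality in \eqref{hat2}.

We have $V'(r)=Dr\,(1-D/\lambda(\kappa,Dr))$ and $\ell\le\frac{19}{20}D$. So $V$ has its minimum at the unique $r_*$ with $\lambda(\kappa,Dr_*)=D$. This point is admissible, and $M=r_*$ there. Lemma \ref{run} gives $|r_*-R_\kappa|\le C$.

For $r\ge r_*$, \eqref{rigid} gives $\lambda\ge D(r/r_*)^{1/2}$, and so $V'(r)\ge\frac12D(r-r_*)$. For $r<r_*$ there are two cases. Either the point is admissible and $\lambda\le D(r/r_*)^{1/2}$, or $\lambda<\ell\le\frac{19}{20}D$. In both cases $-V'(r)\ge\frac1{19}Dr(1-r/r_*)$. Integration yields
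\[
V(r)-\min V\ge cD(r-r_*)^2\qquad\text{for all }r\ge0 .
\]
Insert this and the first inequality of \eqref{hat2} in \eqref{BO}. Since $D\ge c\kappa$ and $\omega\le2\kappa$, we obtain \eqref{hat1}.
\end{proof}

From here on, constants may depend on $R$ and $\lambda_0$, but not on $\Lambda$. The next lemma gives the bounds needed for compactness.

\begin{lem}\label{bounds}
For $u\in\mathfrak t$ and $\psi$ in the form domain of $\hH$,
\begin{gather}
\|B(u)\psi\|\le C\|\omega u\|\,\|(\hH+1)^{1/2}\psi\|,\qquad\pm j_\alpha\le C(\hH+1),\label{b1}\\
W(u)^*(\hH+1)W(u)\le C\,(1+\|\omega^2u\|^2)\,(\hH+1).\label{b2}
\end{gather}
\end{lem}

\begin{proof}
Lemmas \ref{run} and \ref{hat} give $H^f|_0^\kappa\le C\kappa\log(2+\kappa)\,(\hH+1)$. This extends to all $\kappa\ge1$, because the energy of the uncoupled modes $|k|\ge\Lambda$ is at most $\hH$. Split $u$ into pieces $u_n$ supported where $2^n\le\omega<2^{n+1}$. Then
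\[
\|a(u_n)\psi\|\le C\sqrt{n+1}\,\|u_n\|\,\|(\hH+1)^{1/2}\psi\| .
\]
Summing over $n$ and using the commutation relations proves the first bound.

By rotation invariance, $H_\Lambda\mp h_0j_\alpha\ge E(0,h_0)\ge E_\Lambda-h_0R$. This is the second bound. Finally,
\begin{equation}\label{shift}
W(u)^*\hH W(u)=\hH+B(i\omega u)+\|\omega^{1/2}u\|^2+j\cdot c_\Lambda(u),\qquad c_\Lambda(u):=2\Im\int_{|k|<\Lambda}dk\,\rho\,u .
\end{equation}
Since $|c_\Lambda(u)|\le C\|\omega^2u\|$, \eqref{b2} follows from \eqref{b1}.
\end{proof}

Scattering is governed by the spectral measures $\nu_{\alpha,\Lambda}$ of $\hH$ in the vectors $j_\alpha\Psi_\Lambda$, as in the theory of Chew and Low \cite{CL}. We determine their growth. By \eqref{crude} we may pass to a subsequence along which $R_\kappa\to r_\kappa$ for every $\kappa$. Then $r_\kappa^2/\log\kappa\to4$ by \eqref{running}.

\begin{lem}\label{nu}
We have $\nu_{\alpha,\Lambda}([0,x])\le C\log(2+x)$. If $\nu_{\alpha,\Lambda}\to\nu_\alpha$ vaguely along the subsequence, then
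\[
\lim_{x\to\infty}\frac{(\nu_1+\nu_2)([0,x])}{\log x}=4 .
\]
\end{lem}

\begin{proof}
For $|k|<\Lambda$ the pull-through formula reads
\begin{equation}\label{pull}
a_\alpha(k)\Psi_\Lambda=\rho(k)\,(\hH+\omega(k))^{-1}j_\alpha\Psi_\Lambda .
\end{equation}
Let $\nu_\Lambda:=\nu_{1,\Lambda}+\nu_{2,\Lambda}$ and
\[
\Theta_\kappa(x):=\frac1{D(\kappa)}\int_0^\kappa dk\,D'(k)\frac{\omega(k)^2}{(x+\omega(k))^2}.
\]
For $\kappa_0\le\kappa\le\Lambda$, \eqref{pull} and Lemma \ref{hat} give
\begin{equation}\label{taub}
\int\Theta_\kappa\,d\nu_\Lambda=\frac2{D(\kappa)}\langle\Psi_\Lambda,H^f|_0^\kappa\Psi_\Lambda\rangle=R_\kappa^2+O(R_\kappa).
\end{equation}
The function $\Theta_\kappa$ is decreasing, $\Theta_\kappa(\kappa)\ge c$, and $\Theta_\kappa(x)\le\min\{1,2\kappa^2/x^2\}$. This proves the first claim for $x\le\Lambda$. For $x>\Lambda$ use that $\nu_\Lambda$ has total mass $2g^2\le C\log\Lambda$.

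It follows that \eqref{taub} passes to the limit $\nu=\nu_1+\nu_2$. For $0<y<1$ and large $\kappa$,
\[
\Theta_\kappa(y\kappa)\,\nu([0,y\kappa])\le r_\kappa^2+O(r_\kappa)\le\nu([0,\kappa/y])+Cy^2\log(\kappa/y).
\]
As $\kappa\to\infty$ we have $\Theta_\kappa(y\kappa)\to\int_0^1s^2(s+y)^{-2}ds$, and this integral tends to $1$ as $y\to0$. Divide by $\log\kappa$, let $\kappa\to\infty$, and then let $y\to0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main2}}]
(i) By a \emph{word vector} we mean a finite product of operators $W(u)$ and $e^{-it\hH}$ applied to $\Psi_\Lambda$. By \eqref{b2}, the energy of a word vector is bounded uniformly in $\Lambda$ and for $u$ in bounded sets. We also have
\begin{align*}
\|(e^{-it\hH}-1)\psi\|^2&\le2|t|\,\langle\psi,\hH\psi\rangle,\\
\|(W(u)-W(u'))\psi\|&\le|\Im\langle u,u'\rangle|\,\|\psi\|+\|B(u-u')\psi\| .
\end{align*}
With \eqref{b1}, this makes the functions \eqref{corr} equicontinuous on bounded sets. The space $\mathfrak t$ is separable, so a diagonal argument gives a subsequence along which they all converge. We arrange that $R_\kappa$ and $\nu_{\alpha,\Lambda}$ converge as well.

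The limits define a positive semidefinite scalar product on formal linear combinations of words. Let $\cH_\infty$ be the associated Hilbert space and $\Psi_\infty$ the empty word. Left multiplication defines unitary operators $W(u)$ and $e^{-itH_\infty}$. They inherit the Weyl relations, the group law and strong continuity. The spectral measures of $\hH$ in linear combinations of word vectors converge weakly. Hence $H_\infty\ge0$ and $H_\infty\Psi_\infty=0$.

(ii) Put $u_s:=e^{is\omega}u$. Between word vectors,
\[
\frac d{ds}\,e^{is\hH}W(u_{t-s})e^{-is\hH}=i\,c_\Lambda(u_{t-s})\cdot e^{is\hH}\,j\,W(u_{t-s})e^{-is\hH}.
\]
The matrix elements that multiply $c_\Lambda$ are bounded, by Lemma \ref{bounds}. As $\Lambda\to\infty$, $c_\Lambda(u_s)$ converges boundedly to the value at $x=0$ of the Klein--Gordon wave $\cos(s\omega)f_*+\omega^{-1}\sin(s\omega)f$. By finite propagation speed this value is zero for $|s|\le|t|$. Integrating over $s$ proves the claim.

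(iii) Let $\psi$ be a linear combination of word vectors and $\eta\in C_c^\infty(\R)$. The energy of $\eta(\hH)\psi$ converges to that of $\eta(H_\infty)\psi$. The joint distribution of the two components of $Q_\kappa$ in this vector converges weakly, since its characteristic function converges. So \eqref{hat1} and Fatou's lemma give \eqref{sing} on these vectors. They form a core for $H_\infty^{1/2}$.

By density, $|Q_\kappa|/r_\kappa\to1$ in probability in every vector state on $\cH_\infty$. In the Fock representation $Q_\kappa/r_\kappa\to0$ in probability, because the test functions of $Q_\kappa$ are bounded in $\mathfrak h$ as $\kappa\to\infty$. Hence the two representations are disjoint.

By \eqref{pull}, $\langle\Psi_\Lambda,Q_\kappa\Psi_\Lambda\rangle=\langle\Psi_\Lambda,j\Psi_\Lambda\rangle$, and this vector has length at most $\gren\le R$. If $\Psi_\infty$ were quasi-free, the $Q_\kappa/r_\kappa$ would be Gaussian vectors whose means tend to zero and whose laws concentrate on the unit circle. This is impossible.

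(iv) The double commutator identity gives $\langle B(u)\Psi_\Lambda,\hH B(u)\Psi_\Lambda\rangle=\|\omega^{1/2}u\|^2$. So \eqref{b1} bounds $\|B(u)^2\Psi_\Lambda\|$ uniformly in $\Lambda$. Therefore $B(u)\Psi_\Lambda$ is approximated by $(is)^{-1}(W(su)-1)\Psi_\Lambda$ as $s\to0$, uniformly in $\Lambda$ and also in the limit. It follows that scalar products of vectors of the form $e^{it\hH}B(u)\Psi_\Lambda$ converge to those of the limit theory.

Let $u$ be as in the statement and let $\Lambda$ be large. Define $\tilde u\in C_c^\infty((1,\infty))$ by $\tilde u(x):=4\pi|k|x\rho(k)u(k)$ at $\omega(k)=x$, and put $b(t):=\int dx\,e^{-itx}\tilde u(x)$. The vector $\psi(t):=e^{it\hH}a_\alpha^*(e^{-it\omega}u)\Psi_\Lambda$ satisfies $\psi'(t)=-ib(t)e^{it\hH}j_\alpha\Psi_\Lambda$. Together with \eqref{pull} this gives
\begin{align*}
\|\psi(t)-\psi(s)\|^2&=\int d\nu_{\alpha,\Lambda}(x)\,\Big|\int_s^tdr\,b(r)e^{irx}\Big|^2,\\
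\|\psi(t)\|^2&=\|u\|^2+\int d\nu_{\alpha,\Lambda}(x)\,\Big|\int dy\,\frac{e^{-ity}\tilde u(y)}{x+y}\Big|^2 .
\end{align*}
The function $b$ is a Schwartz function. Integration by parts bounds both inner integrals by $C_u/(1+x)$. It gives an additional factor $(1+\min\{|s|,|t|\})^{-1}$ in the first if $st>0$, and $(1+|t|)^{-1}$ in the second.

By Lemma \ref{nu}, both identities hold in the limit theory, with $\nu_\alpha$ in place of $\nu_{\alpha,\Lambda}$. Hence $\Psi^\pm_\alpha(u)$ exist and have norm $\|u\|$. Moreover, with $k=\sqrt{x^2-1}$,
\[
\|\Psi_\alpha^+(u)-\Psi_\alpha^-(u)\|^2=4\pi^2\int|\tilde u|^2\,d\nu_\alpha=\int4\pi k^2x\,|u(k)|^2\,d\nu_\alpha(x).
\]
The left side is at most $4\|u\|^2=4\int4\pi kx\,|u(k)|^2dx$. So $\nu_\alpha$ is absolutely continuous on $(1,\infty)$, and
\[
k^2\sigma_\alpha(k)=\pi k\,\frac{d\nu_\alpha}{dx}\le4\pi .
\]
Since $dx=k\,dk/\omega(k)$, we have $\int_0^pk^2\sigma_\alpha\,dk/\omega(k)=\pi\,\nu_\alpha((1,\omega(p)])$. Lemma \ref{nu} now gives \eqref{cross}.
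\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{recoil}}]
Let $T_P:=H_{P,\Lambda}-H_\Lambda$. Then $0\le T_P\le(P^2+(H^f)^2)/m$. The standard estimate
\[
\|j\cdot\Phi|_0^\Lambda\psi\|\le\tfrac12\|H^f\psi\|+Cg^2\Lambda\|\psi\|
\]
gives $|E_\Lambda|\le Cg^2\Lambda$ and $\|H^f(\hH+1)^{-1}\|\le Cg^2\Lambda$. Therefore
\[
0\le(\hH+1)^{-1}-(\hH+T_P+1)^{-1}\le(\hH+1)^{-1}T_P(\hH+1)^{-1}\le\frac{Cg^4\Lambda^2}m\longrightarrow0 .
\]
Hence $(e^{-it(\hH+T_P)}-e^{-it\hH})(\hH+1)^{-1/2}\to0$ in norm. Word vectors have bounded energy, so the propagators in \eqref{corr} can be replaced one at a time.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AH} A.~Arai, M.~Hirokawa, On the existence and uniqueness of ground states of a generalized spin-boson model, \emph{J. Funct. Anal.} 151 (1997) 455.
\bibitem{BK} D.~Brydges, T.~Kennedy, Mayer expansions and the Hamilton--Jacobi equation, \emph{J. Stat. Phys.} 48 (1987) 19.
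\bibitem{CL} G.~F.~Chew, F.~E.~Low, Effective-range approach to the low-energy $p$-wave pion-nucleon interaction, \emph{Phys. Rev.} 101 (1956) 1570.
\bibitem{CKMR} G.~Cuomo, Z.~Komargodski, M.~Mezei, A.~Raviv-Moshe, Spin impurities, Wilson lines and semiclassics, arXiv:2202.00040.
\bibitem{DM} T.~N.~Dam, J.~S.~M\o ller, Asymptotics in spin-boson type models, \emph{Commun. Math. Phys.} 374 (2020) 1389.
\bibitem{DP} D.-A.~Deckert, A.~Pizzo, Ultraviolet properties of the spinless, one-particle Yukawa model, arXiv:1208.2646.
\bibitem{DG} J.~Derezi\'nski, C.~G\'erard, Asymptotic completeness in quantum field theory. Massive Pauli--Fierz Hamiltonians, \emph{Rev. Math. Phys.} 11 (1999) 383.
\bibitem{Du} F.~Dunlop, Zeros of the partition function and Gaussian inequalities for the plane rotator model, \emph{J. Stat. Phys.} 21 (1979) 561.
\bibitem{Ec} J.-P.~Eckmann, A model with persistent vacuum, \emph{Commun. Math. Phys.} 18 (1970) 247.
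\bibitem{FHV} M.~Falconi, B.~Hinrichs, J.~Valent\'in Mart\'in, Wave function renormalization for particle-field interactions, arXiv:2603.07045.
\bibitem{Fr} J.~Fr\"ohlich, Existence of dressed one electron states in a class of persistent models, \emph{Fortschr. Phys.} 22 (1974) 159.
\bibitem{Fu} S.~Futakuchi, The effective mass of the Pauli--Fierz electron: a cutoff-independent lower bound and the breakdown of mass renormalization, arXiv:2610.34125.
\bibitem{GJ} J.~Glimm, A.~Jaffe, The $\lambda\phi^4_2$ quantum field theory without cutoffs. IV, \emph{J. Math. Phys.} 13 (1972) 1568.
\bibitem{Gr} L.~Gross, The relativistic polaron without cutoffs, \emph{Commun. Math. Phys.} 31 (1973) 25.
\bibitem{HHW} T.~Hara, T.~Hattori, H.~Watanabe, Triviality of hierarchical Ising model in four dimensions, \emph{Commun. Math. Phys.} 220 (2001) 13.
\bibitem{HL} O.~J.~Heilmann, E.~H.~Lieb, Theory of monomer-dimer systems, \emph{Commun. Math. Phys.} 25 (1972) 190.
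\bibitem{HLV} B.~Hinrichs, J.~Lampart, J.~Valent\'in Mart\'in, Ultraviolet renormalization of spin boson models I, arXiv:2502.04876.
\bibitem{Ko} J.~M.~Kosterlitz, Phase transitions in long-range ferromagnetic chains, \emph{Phys. Rev. Lett.} 37 (1976) 1577.
\bibitem{Lee} T.~D.~Lee, Some special examples in renormalizable field theory, \emph{Phys. Rev.} 95 (1954) 1329.
\bibitem{LS} E.~H.~Lieb, A.~D.~Sokal, A general Lee--Yang theorem for one-component and multicomponent ferromagnets, \emph{Commun. Math. Phys.} 80 (1981) 153.
\bibitem{LZ} S.~L.~Lukyanov, A.~B.~Zamolodchikov, Integrable circular brane model and Coulomb charging at zero temperature, \emph{J. Stat. Mech.} (2004) P05003.
\bibitem{PL} O.~Penrose, J.~L.~Lebowitz, On the exponential decay of correlation functions, \emph{Commun. Math. Phys.} 39 (1974) 165.
\bibitem{Pi} A.~Pizzo, One-particle (improper) states in Nelson's massless model, \emph{Ann. Henri Poincar\'e} 4 (2003) 439.
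\bibitem{Po} J.~Polchinski, Renormalization and effective Lagrangians, \emph{Nucl. Phys. B} 231 (1984) 269.
\bibitem{PST} I.~Ya.~Pomeranchuk, V.~V.~Sudakov, K.~A.~Ter-Martirosyan, Vanishing of renormalized charges in field theories with point interaction, \emph{Phys. Rev.} 103 (1956) 784.
\bibitem{SF} M.~Suzuki, M.~E.~Fisher, Zeros of the partition function for the Heisenberg, ferroelectric, and general Ising models, \emph{J. Math. Phys.} 12 (1971) 235.
\bibitem{W1} K.~G.~Wilson, Model Hamiltonians for local quantum field theory, \emph{Phys. Rev.} 140 (1965) B445.
\bibitem{W2} K.~G.~Wilson, Model of coupling-constant renormalization, \emph{Phys. Rev. D} 2 (1970) 1438.
\end{thebibliography}

\end{document}
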